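# Every connected real linear algebraic group is rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the underlying variety of every connected linear algebraic group over $\mathbb R$ is birational over $\mathbb R$ to an affine space. The main new cases are the compact groups $E_6$, $E_7$ and $E_8$.

## 1. Introduction

A variety is *rational* if it is birational, over its ground field, to an affine space. It is *stably rational* if its product with some affine space is rational. Connected linear algebraic groups over an algebraically closed field are rational (Chevalley). Over general fields, even adjoint semisimple groups can fail to be stably rational [M].

Over $\mathbb R$, the best previous results that I know are these.

* The compact groups $SO(n)$, $SU(n)$ and $Sp(n)$ are classically known to be rational. Platonov and Chernousov proved that $\mathrm{Spin}(n)$ is rational [PC].
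* Chernousov proved that a compact semisimple group **with no factor of type $E_6,E_7,E_8$** is **stably** rational [Ch]; see [Th, §3.4].
* Thắng extended this to semisimple real groups with no compact factor of these three types [Th, Proposition 3.5].

The rationality theorems for type $E$ over general fields in [CP] assume isotropy (see also the recent list in [Č]), so they do not cover the compact groups.

**Theorem.** *Every connected linear algebraic group over $\mathbb R$ is rational over $\mathbb R$.*

This goes beyond the earlier results in two ways. It covers compact $E_6,E_7,E_8$, for which, to my knowledge, even stable rationality was open. It also replaces stable rationality by rationality for all groups, including arbitrary central quotients of products. I claim no novelty for individual simple groups of classical type.

**Method.** Timashev [Tim] computes $\pi_0G(\mathbb R)$ from the cohomology sequence of the universal cover. He uses a Cartan decomposition to move the relevant cocycles into a torus, and then calculates in a cocharacter lattice modulo $2$. We make a similar calculation for a compact torus over function fields of real varieties, with the Iwasawa decomposition in place of the Cartan decomposition. Signs are replaced by elements of the field modulo sums of two squares. These are Weisfeiler's structure constants for groups split by a quadratic extension [W].

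For $E_8$ the lattice calculation is governed by the sum of 32 squares. This was suggested by Semenov's invariant of degree 5 (see [GS]), although we do not use that invariant. The other main ingredient realizes forms of $E_7/E_6$, birationally, as linear sections of a minimal nilpotent orbit. The use of similarity factors in §7 follows an idea of [Ch] and [M].

## 2. Conventions and standard facts

The symbols $G_2,F_4,E_6,E_7,E_8$ denote the compact simply connected real algebraic groups. The symbol $\sim$ denotes birational equivalence.

Throughout, $F$ is a formally real extension of $\mathbb R$. The function field of an irreducible real variety with a smooth real point is such a field. Put
$$K=F(i),\qquad A=F^\times/N_{K/F}K^\times .$$
The group $A$ has exponent 2. Let $D(n)$ be the set of nonzero sums of $n$ squares in $F$.

A subgroup $H\subset G$ has the *Witt property* if $H^1(F,H)\to H^1(F,G)$ has trivial kernel for every $F$. The generic fibre of $G\to G/H$ is then a trivial torsor, so
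$$G\sim H\times G/H .$$
For twisting and exact sequences in Galois cohomology see [Se, I.5].

We use quadratic forms over $F$ and hermitian forms over $K$. In both cases
$$\langle\!\langle a_1,\dots,a_m\rangle\!\rangle=\bigotimes_j\langle1,a_j\rangle$$
is a Pfister form, and the pure part $\pi'$ of a Pfister form $\pi$ is defined by $\pi=\langle1\rangle\perp\pi'$. A *value* is always nonzero. Besides Witt cancellation, we use the following standard facts; for quadratic forms see [L, Chapters VIII and X].

**(Q1)** A hermitian form $h$ over $K$, or over the Hamilton quaternions over $F$, is determined by the quadratic form $h(v,v)$ (Jacobson). Odd integers are not zero divisors in the Witt ring.

**(Q2)** The values of a Pfister form are exactly its similarity factors. In particular they form a group, and similar Pfister forms are isometric.

**(Q3)** Let $\pi,\tau$ be Pfister forms, with $\pi$ anisotropic. If they have a common subform of dimension $>\frac12\dim\tau$, then $\pi$ is the product of $\tau$ and a Pfister form.

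The hermitian versions of (Q2) and (Q3) follow from the quadratic ones by (Q1).

**(Q4)** Let $n$ be a power of 2. If a quadratic form $q$ is similar to a subform of $n\langle1\rangle$ and $\dim q>n/2$, then the group of spinor norms of $SO(q)(F)$ is $D(n)$.

To see (Q4), scale $q$ to be a subform. For $\lambda\in D(n)$, both $q$ and $\lambda q$ are subforms of $n\langle1\rangle$. Their spaces meet, so $\lambda$ is a ratio of two values of $q$. The reverse inclusion follows from (Q2).

A smooth quadric of positive dimension with a rational point is rational. Choosing orthonormal vectors one at a time and using Witt cancellation therefore shows that $SO(n)$, $SU(n)$ and $Sp(n)$ are rational. The same argument applies to $G_2$, which acts simply transitively on orthonormal triples $(p,q,r)$ of pure octonions with $r\perp pq$.

We also need a variant of the usual pure subform argument.

**Lemma 2.1.** *Let $\rho$ be a Pfister form, and let $b$ be a value of $\rho\otimes\langle\!\langle b_1,\dots,b_m\rangle\!\rangle'$. Then $b_1$ can be made equal to $b$ by a sequence of the following operations:*

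1. *changing the tuple without changing the isometry class of $\langle\!\langle b_1,\dots,b_m\rangle\!\rangle$;*
2. *multiplying one entry by a value of $\rho$.*

*Proof.* We use induction on $m$. The case $m=1$ is clear.

For $j\ge2$, the operations allow us to multiply $b_j$ by any value $r+b_1r'$ of $\rho\otimes\langle\!\langle b_1\rangle\!\rangle$, where each of $r,r'$ is zero or a value of $\rho$. This is clear if $rr'=0$. Otherwise multiply $b_1$ by $r'/r$, multiply $b_j$ by one plus the new first entry, restore $b_1$, and multiply $b_j$ by $r$.

Write $b=b_1r+z$, where $r$ is zero or a value of $\rho$, and $z$ is zero or a value of $\rho\otimes\langle\!\langle b_1\rangle\!\rangle\otimes\langle\!\langle b_2,\dots,b_m\rangle\!\rangle'$. If $z=0$, we are done. Otherwise, by induction we can make $b_2=z$. If $r=0$, swap the first two entries. If $r\neq0$, use $\langle\!\langle b_1r,z\rangle\!\rangle\cong\langle\!\langle b,b_1rz\rangle\!\rangle$. ∎

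## 3. Torsors under a maximal torus

Let $G$ be compact and simply connected. Let $T$ be a maximal torus and $\Lambda$ its cocharacter lattice. Since $T$ is a product of circles,
$$H^1(F,T)=\Lambda\otimes A .$$
We call the elements of this group *states* and write them multiplicatively. Every state comes from $H^1(F,T[2])$. A state is *neutral* if its image in $H^1(F,G)$ is trivial.

For a root $\gamma$ and a state $c$ we have an element $\gamma(c)\in A$. A *move along $\gamma$ with factor $x$* is the replacement
$$c\longmapsto c\cdot\gamma^\vee(x),$$
where $x$ is a value of the hermitian form $\langle1,\gamma(c)\rangle$.

**Lemma 3.1.**

(a) *Moves preserve the image of a state in $H^1(F,G)$.*

(b) *Every neutral state is obtained from $1$ by moves.*

(c) *Let $L$ be the semisimple subgroup attached to a set of simple roots. Every class in the kernel of $H^1(F,L)\to H^1(F,G)$ comes from $H^1(F,T\cap L)$.*

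*Proof.* Let $S_\gamma\cong SU(2)$ be the subgroup attached to $\gamma$, and put $M_\gamma=TS_\gamma$. The twist ${}^cS_\gamma$ is $SL_1(Q)$, where $Q$ is the quaternion algebra $(-1,-\gamma(c))$. Its norm is the quadratic form of the hermitian form $\langle1,\gamma(c)\rangle$.

We have ${}^cM_\gamma/T=SL_1(Q)/U(1)$. The kernel of $H^1(F,U(1))\to H^1(F,SL_1(Q))$ consists of the classes of reduced norms. By twisting, two states have the same image in $H^1(F,M_\gamma)$ exactly when they differ by a move along $\gamma$. This proves (a).

Let $M\supset T$ be a subgroup whose complexification is a Levi subgroup of a standard parabolic $P\subset G_{\mathbb C}$. The map
$$G/M\longrightarrow R_{\mathbb C/\mathbb R}(G_{\mathbb C}/P)$$
is an open immersion, because $P$ and $\bar P$ are opposite. By the Iwasawa decomposition, the complement has no real points. By the Artin–Lang theorem it has no $F$-points. Thus $(G/M)(F)=(G_{\mathbb C}/P)(K)$.

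Neutral states are the classes of the fibres of $G\to G/T$ over $F$-points. These points are now the Borel subgroups of the split group $G_K$. By the Bruhat decomposition, any two are joined by a chain in which consecutive members have the same image in some $G/M_\gamma$. This proves (b).

A torsor $E$ as in (c) is a fibre of $G\to G/L$. Then $E/(T\cap L)$ is a fibre of $G/T\to G/TL$ over an $F$-point. It has an $F$-point, because every parabolic $K$-subgroup of $G_K$ contains a Borel $K$-subgroup. ∎

## 4. The neutral states of $E_8$

In this section $G=E_8$. Forms are hermitian, diagonal entries are taken in $A$, and
$$\varphi=16\langle1\rangle=\langle\!\langle1,1,1,1\rangle\!\rangle .$$

Take vectors $\varepsilon_1,\dots,\varepsilon_9$ with $(\varepsilon_i,\varepsilon_j)=\delta_{ij}-\frac19$. The roots are $\varepsilon_i-\varepsilon_j$ and $\pm(\varepsilon_i+\varepsilon_j+\varepsilon_k)$, with distinct indices. The sublattice $A_8$ has odd index 3 in $\Lambda$. Hence states are tuples
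$$c=(c_1,\dots,c_9)\in A^9,\qquad c_1\cdots c_9=1 .$$
Put $h_c=\langle c_1,\dots,c_9\rangle$. There are two kinds of moves.

* A *binary move* multiplies $c_i$ and $c_j$ by a value of $\langle1,c_ic_j\rangle$. This is a change of diagonalization of $\langle c_i,c_j\rangle$.
* A *triple move at $(c_i,c_j,c_k)$* multiplies the other six entries by a value of $\langle1,c_ic_jc_k\rangle$.

For the second description, note that $3(\varepsilon_1+\varepsilon_2+\varepsilon_3)$ is the vector $(2,2,2,-1,\dots,-1)$ of $A_8$.

Any two diagonalizations of an anisotropic form are connected by binary moves: combine entries successively to obtain the desired first entry, cancel it, and repeat.

Call a form *admissible* if it is isometric to
$$\langle1\rangle\perp d\langle\!\langle x,y,e\rangle\!\rangle\qquad\text{with}\qquad \langle\!\langle x,y,e,d\rangle\!\rangle\cong\varphi. \tag{1}$$
By cancellation and (Q2), the condition on the right holds for every presentation of this shape if it holds for one. Admissible forms are subforms of $\varphi$, so they are anisotropic.

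**Lemma 4.1.** *Let $(V,h)$ be admissible, and let $W\subset V$ have dimension 2 or 3. There are a decomposition $W=\langle u\rangle\perp U$ and an element $d$, with $u$ a value of $\langle1,d\rangle$, having the following property. Every diagonalization $U\cong\langle dx\rangle$ or $U\cong\langle dx,dy\rangle$ extends to a diagonalization*
$$V\cong\langle u,dx,dy,\ ud,dxy,de,dex,dey,dexy\rangle \tag{2}$$
*with $\langle\!\langle x,y,e,d\rangle\!\rangle\cong\varphi$, in which $W$ occupies the first two or three places.*

*Proof.* Choose $v$ with $h(v,v)=1$ and $v^\perp\cong d_0\psi$ as in (1). Choose a hyperplane $U$ of $W$ contained in $v^\perp$. Write $W=Kp\perp U$ and put $u=h(p,p)$.

Choose a plane in $U^\perp$ containing $p$ and $v$. Its form is $\langle1,d\rangle\cong\langle u,ud\rangle$ for some $d$. Thus $v^\perp$ contains $\langle d\rangle\perp U$.

By (Q2), $v^\perp\cong d\psi$. So $\psi$ contains $\langle1,x\rangle$ or $\langle1,x,y\rangle$, respectively. By (Q3), $\psi\cong\langle\!\langle x,y,e\rangle\!\rangle$ for suitable remaining entries. Witt cancellation gives (2). ∎

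**Proposition 4.2.** *If $c$ is neutral, then $h_c$ is admissible.*

*Proof.* The form $h_1$ is admissible. Binary moves and permutations preserve admissibility.

Consider the reflection in $\varepsilon_i+\varepsilon_j+\varepsilon_k$, and let $W$ be the corresponding coordinate subspace. The reflection replaces $W\perp W^\perp$ by $W\perp(\det W)W^\perp$. In (2) we have $\det W=uxy$, so the new form is
$$\langle u,dx,dy,dxy,ud\rangle\perp deu\langle\!\langle x,y\rangle\!\rangle\ \cong\ \langle1\rangle\perp d\langle\!\langle x,y,eu\rangle\!\rangle .$$
Since $u$ is a value of $\langle1,d\rangle$, we have $\langle\!\langle x,y,eu,d\rangle\!\rangle\cong\langle\!\langle x,y,e,d\rangle\!\rangle$. The new form is therefore admissible.

So the whole Weyl group preserves admissibility. Every move is conjugate under the Weyl group to a binary move. Now apply Lemma 3.1(b). ∎

Put $\alpha=\varepsilon_8-\varepsilon_9$ and $\beta=\varepsilon_7-\varepsilon_9$. The roots orthogonal to $\alpha$ define a subgroup $E_7\subset E_8$. Those orthogonal to both $\alpha$ and $\beta$ define $E_6\subset E_7$. Choose simple roots $\alpha_1,\dots,\alpha_8$, in Bourbaki's numbering, so that $\alpha$ is the highest root and $\alpha_8=\alpha-\beta$.

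The states of $E_6$ are identified with the states satisfying $c_7=c_8=c_9$. Binary and triple moves at indices $\le6$ are moves of $E_6$. Put
$$\theta(d,e)=(d,d,e,e,de,de,1,1,1).$$

**Proposition 4.3.** *A state of $E_6$ that is neutral in $E_8$ can be changed into some $\theta(d,e)$ by moves of $E_6$.*

*Proof.* Apply Lemma 4.1 to the span $W\cong\langle t,t,t\rangle$ of the last three coordinate vectors. The plane $U$ contains a nonzero vector in the span of the first two of them. Its value is $tr$, where $r$ is a value of $\langle1,1\rangle$. Its orthogonal complement in $W$ is $t\langle r,1\rangle$. Hence $u=tn$, where $n$ is a value of $\langle1,r\rangle$.

We may take $dx=tr$. Comparing determinants gives $dy=tnr$. By (2), binary moves in the first six places give
$$(tnd,\ dn,\ de,\ etr,\ etnr,\ den;\ t,t,t).$$
The triple move at $(dn,de,den)$ with factor $u$ gives
$$(d,\ dn,\ de,\ enr,\ er,\ den;\ n,n,n).$$
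The triple move at $(d,de,er)$ with factor $n$ gives
$$(d,\ d,\ de,\ er,\ er,\ de;\ 1,1,1).$$
Finally, $\langle er,er\rangle\cong\langle e,e\rangle$. ∎

**Proposition 4.4.** *Let $c$ be neutral and put $a=\alpha(c)$.*

(a) *The form $\langle1,a\rangle$ is a subform of $\varphi$.*

(b) *If $\langle\!\langle a,b\rangle\!\rangle$ is a subform of $\varphi$, then the twist of $E_8$ by $c\cdot\alpha^\vee(-b)$ has $F$-rank at least 3.*

*Proof.* We use only moves along roots whose inner product with $\alpha$ is even. Such moves preserve $a$ and commute with multiplication by $\alpha^\vee(-b)$. They therefore preserve the twisted group in (b).

Apply Lemma 4.1 to the last two coordinates. Then $a=udx$, and binary moves give
$$(ud,dy,dxy,de,dex,dey,dexy;\ u,dx).$$
Make the triple move at $(dxy,de,dexy)$ with factor $u$. With $Y=udy$, the result is
$$(d,\ Y,\ adY,\ de,\ ae,\ eY,\ adeY;\ 1,a).$$
Up to the order of the first seven entries, this is
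$$\big(a\langle\!\langle b_1,b_2,b_3\rangle\!\rangle';\ 1,a\big), \tag{3}$$
where $(b_1,b_2,b_3)=(ad,aY,e)$. Its form is $\langle1\rangle\perp a\langle\!\langle b_1,b_2,b_3\rangle\!\rangle$. Proposition 4.2 gives $\langle\!\langle a,b_1,b_2,b_3\rangle\!\rangle\cong\varphi$, which proves (a).

In (b), cancellation shows that $b$ is a value of $\langle\!\langle a\rangle\!\rangle\otimes\langle\!\langle b_1,b_2,b_3\rangle\!\rangle'$. Both operations of Lemma 2.1, for $\rho=\langle\!\langle a\rangle\!\rangle$, can be performed on (3). The first uses binary moves in the first seven places. To multiply $b_3$ by a value $r$ of $\rho$, make the triple move at $(ab_1,ab_2,ab_1b_2)$ with factor $r$, and restore the last two entries by a move along $\alpha$. We may thus assume that $b_1=b$.

In $c\cdot\alpha^\vee(-b)$ the eighth entry is now $-b$. For each $m\in\{b_2,b_3,b_2b_3\}$, take the root $\varepsilon_8+\varepsilon_i+\varepsilon_j$, where $i,j$ are the places of $am$ and $ab_1m$ in (3). These three roots are mutually orthogonal, and each takes the value $-1$ on the state. They give three commuting split groups $SL_2$, and hence a split torus of rank 3. ∎

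## 5. The groups $F_4$ and $E_6$

In this section forms are quadratic. Let $\mathbb O$ be the real division octonions, with norm $n$. Let $J=H_3(\mathbb O)$ be the Albert algebra, with cubic norm $\det$, quadratic operators $U_z$, and quadratic form $Q(z)=\frac12\operatorname{tr}z^2$.

Then $F_4=\operatorname{Aut}J$. The group $E_6$ consists of the complex linear maps of $J_{\mathbb C}$ preserving $\det$ and $\operatorname{tr}(z\circ\bar z)$. For these models and their standard subgroups see [Y]. We use the following classical results of Albert–Jacobson and Springer [SV, Chapter 5].

**(J1)** An Albert algebra whose norm is similar to that of $J_F$ is of the form $H_3(\mathbb O_F,\Gamma)$, with $\Gamma$ diagonal.

**(J2)** Two reduced Albert algebras are isomorphic if and only if their coordinate octonion algebras are isomorphic and their forms $Q$ are isometric.

**Proposition 5.1.** *The group $F_4$ is rational.*

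*Proof.* By (J2), $G_2\subset F_4$ has the Witt property. It suffices to show that $F_4/G_2$ is rational.

For a primitive idempotent $p$, let $V_9(p)$ be the trace-zero part of its Peirce $0$-space, and let $V_{16}(p)$ be its Peirce $\frac12$-space. Cancellation gives
$$V_9(p)\perp V_{16}(p)\cong25\langle1\rangle. \tag{4}$$
A unit vector $u\in V_{16}(p)$ determines the unit vector $s=2u^2-p-1\in V_9(p)$. The chain $F_4\supset \mathrm{Spin}(9)\supset \mathrm{Spin}(7)\supset G_2$ identifies $F_4/G_2$ with the variety of triples $(p,u,u')$, where $u'$ is a unit vector in $s^\perp\subset V_9(p)$.

The primitive idempotents are birationally parametrized by $(x,y)\in\mathbb O^2$:
$$p=vv^*/\lambda,\qquad v=(1,x,y)^t,\qquad \lambda=1+n(x)+n(y).$$
The derivative of $\det$ in the direction $p$ is a quadratic form whose nondegenerate part is $\langle1\rangle\perp-V_9(p)$. The element $vv^*$ is obtained from $\operatorname{diag}(1,0,0)$ by two elementary transformations, which preserve $\det$. Hence
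$$\langle1\rangle\perp-V_9(p)\cong\lambda\big(\langle1\rangle\perp9\langle-1\rangle\big),$$
so $V_9(p)\cong\langle1\rangle\perp8\langle\lambda\rangle$. Thus $s^\perp\cong8\langle\lambda\rangle$.

It follows that $\mathbb R(F_4/G_2)$ is the function field over $\mathbb R(x,y)$ of the product of two quadrics:
$$\{w\in\mathbb O: n(w)=\lambda\}\quad\text{and}\quad\{u\in V_{16}(p):Q(u)=1\}.$$
The first gives the function field of the rational real quadric $n(w)=1+n(x)+n(y)$. Over this field $V_9(p)\cong9\langle1\rangle$, so $V_{16}(p)\cong16\langle1\rangle$ by (4). The second quadric is then rational. ∎

Let $\mathrm{Spin}(8)\subset F_4$ be the subgroup fixing the three diagonal idempotents, and let $Z_8$ be its centre. It acts on the three off-diagonal spaces by its three nontrivial characters. The twists of $J$ by $H^1(F,Z_8)$ are exactly the algebras $H_3(\mathbb O_F,\Gamma)$.

In $E_6$, this $\mathrm{Spin}(8)$ is the derived centralizer of a two-dimensional torus. It therefore belongs to a root subsystem $D_4$. All such subsystems are conjugate, so we may assume that its simple roots are
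$$\varepsilon_1-\varepsilon_2,\quad\varepsilon_3-\varepsilon_4,\quad\varepsilon_5-\varepsilon_6,\quad\varepsilon_2+\varepsilon_4+\varepsilon_6 .$$
The centre is generated by the products of two of the first three coroots, evaluated at $-1$. Thus a class $(d,e)\in H^1(F,Z_8)$ gives the state $\theta(d,e)$. The off-diagonal part of the corresponding twist of $Q$ is $8\langle d,e,de\rangle$.

**Lemma 5.2.** *A class in $H^1(F,Z_8)$ that becomes trivial in $E_8$ is already trivial in $F_4$.*

*Proof.* The hermitian form of $\theta(d,e)$ is $\langle1\rangle\perp\langle\!\langle1,d,e\rangle\!\rangle$. Proposition 4.2 therefore gives an isometry of quadratic forms $8\langle1,d,e,de\rangle\cong32\langle1\rangle$. Apply cancellation and (J2). ∎

**Proposition 5.3.** *The group $E_6$ is rational. It has the Witt property in $E_8$, and hence in $E_7$.*

*Proof.* The Witt property follows from Lemma 3.1(a) and (c), Proposition 4.3 and Lemma 5.2.

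Consider the real variety $\Sigma=\{z\in J_{\mathbb C}:z^{-1}=\bar z\}$. It is rational by the Cayley transform $y\mapsto(y-i)(y+i)^{-1}$, $y\in J$. Its subvariety $\Sigma_1=\{\det z=1\}$ is $E_6/F_4$.

Let $\zeta\in U(1)$ act by $\zeta^{-1},1,\zeta$ on the Peirce $1$-, $\frac12$- and $0$-spaces of a fixed primitive idempotent. This action preserves $\Sigma$ and multiplies $\det$ by $\zeta$. So $\Sigma\cong\Sigma_1\times U(1)$, and $E_6/F_4\times\mathbb A^1$ is rational.

Let $z\in\Sigma_1(F)$ be the generic point. If $g\in E_6$ sends $1$ to $z$, then $U_z=g\bar g^{-1}$. Hence the $F_4$-torsor over $z$ corresponds to the Albert algebra
$$J_z=\{w\in J_K:w=U_z\bar w\},$$
with unit $z$ and norm $\det$.

The element $w_0=1+z$ is invertible and satisfies $w_0=z\bar w_0$, so $U_{w_0}=U_zU_{\bar w_0}$. Thus $U_{w_0}$ maps $J_F$ onto $J_z$, and it multiplies $\det$ by a scalar. By (J1), the torsor comes from $Z_8$. It is trivial in $E_6$, so it is trivial by Lemma 5.2.

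Therefore $E_6\sim F_4\times E_6/F_4\sim\mathbb A^{52}\times E_6/F_4$, which is rational. ∎

## 6. The groups $E_7$ and $E_8$

Forms are again hermitian. Let $\mathfrak g=\operatorname{Lie}E_8$. Choose root vectors $v_\gamma$ and an invariant bilinear form $\kappa$ with $\bar v_\gamma=-v_{-\gamma}$ and $\kappa(v_\gamma,v_{-\gamma})=1$, normalized so that coroots have square length 2. Put $H(x,y)=-\kappa(x,\bar y)$.

Let $\mathcal O$ and $\mathcal O_2$ be the $E_8(\mathbb C)$-orbits of $v_\alpha$ and of $(v_\alpha,v_\beta)$. Regard them as real varieties by Weil restriction. For $a,b\in F^\times$ define the $F$-varieties
$$X_a=\{x\in\mathcal O:H(x,x)=a\},$$
$$X_{a,b}=\{(x,y)\in\mathcal O_2:H(x,x)=a,\ H(y,y)=b,\ H(x,y)=0\}.$$

The stabilizer of the plane spanned by $v_\alpha,v_\beta$ acts on it as the full group $GL_2$. Hence
$$X_{a,b}\cong X_{a',b'}\quad\text{if}\quad\langle a,b\rangle\cong\langle a',b'\rangle. \tag{5}$$
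By the Bruhat decomposition, the pairs of conjugates of this plane that are dual under $\kappa$ form a single orbit. The same holds for the line spanned by $v_\alpha$. It follows that
$$X_1=E_8/E_7,\qquad X_{1,1}=E_8/E_6 .$$
Over $\bar F$, the varieties $X_a$ and $X_{a,b}$ become these homogeneous spaces by scaling. The fibres of $X_{a,b}\to X_a$ are forms of $E_7/E_6$, of dimension 55.

A point $x\in X_a(F)$ gives a neutral state $c$ with $\alpha(c)=a$. Indeed, choose a Borel $K$-subgroup stabilizing $Kx$, and let $c$ be its state as in Lemma 3.1. The resulting isomorphism ${}^c\mathfrak g\cong\mathfrak g_F$ takes the $\alpha$-root line to the hermitian line $Kx\cong\langle a\rangle$.

**Proposition 6.1.** *Let $x\in X_a(F)$, and suppose that $\langle\!\langle a,b\rangle\!\rangle$ is a subform of $\varphi$. Then the fibre $\Phi$ of $X_{a,b}\to X_a$ over $x$ is rational over $F$.*

*Proof.* **Step 1: an isotropic form of $\mathfrak g$.** Put $h_x=-[x,\bar x]/a$. Let $\mathfrak s\subset\mathfrak g_F$ be the three-dimensional subalgebra spanned over $K$ by $x,h_x,\bar x$. The even and odd eigenspaces of $\operatorname{ad}h_x$ give a decomposition $\mathfrak g_F=\mathfrak k\oplus\mathfrak p$ over $F$.

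Let $\mathfrak g'$ be the same vector space, with the bracket on $\mathfrak p\times\mathfrak p$ multiplied by $-1/b$. Its invariant form is $\kappa$ on $\mathfrak k$ and $-\kappa/b$ on $\mathfrak p$. This Lie algebra is the twist of $\mathfrak g$ by $c\cdot\alpha^\vee(-b)$. By Proposition 4.4, the group $G'=\operatorname{Aut}\mathfrak g'$ has $F$-rank at least 3.

Let $\mathcal O'\subset\mathfrak g'$ be the minimal nilpotent orbit, an $F$-variety of dimension 58. Let $\mu:\mathfrak g'\to\mathfrak s$ be the orthogonal projection.

**Step 2: a linear section of $\mathcal O'$.** For $y\in\Phi$, put $h_y=-[y,\bar y]/b$ and
$$\iota(y)=ih_y+y+\bar y\in\mathfrak g' .$$
This is the usual Cayley transform of $\mathfrak{sl}_2$-triples. The element $\iota(y)$ lies in a root subalgebra $\mathfrak{sl}_2$ and has square length $-2+2=0$ in $\mathfrak g'$. It is nonzero, so it belongs to $\mathcal O'$.

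Since $(\alpha,\beta)=1$, we have $\mu(\iota(y))=ih_x/2$. Moreover, $y$ and $\bar y$ are the components of $\iota(y)$ with $\operatorname{ad}h_x$-eigenvalues $1$ and $-1$. We obtain an $F$-morphism
$$\iota:\Phi\longrightarrow\Psi:=\mathcal O'\cap\mu^{-1}(ih_x/2)$$
that is injective on geometric points. It suffices to show that $\Psi$ is irreducible, rational and of dimension 55, for then $\iota$ is birational.

**Step 3: a ruling of $\mathcal O'$ by three-dimensional linear spaces.** By Tits's classification [Ti], a group of type $E_8$ and $F$-rank at least 3 is split or has index $E_{8,4}^{28}$. In both cases the vertices $6,7,8$ are distinguished.

Choose a parabolic $F$-subgroup of $G'$ corresponding to these vertices, a Levi $F$-subgroup, and a compatible system of simple roots. In this step, root notation refers to that system. The root spaces of
$$\alpha,\quad\alpha-\alpha_8,\quad\alpha-\alpha_8-\alpha_7,\quad-\alpha_8,\quad-\alpha_8-\alpha_7$$
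are weight spaces of the split centre of the Levi subgroup. They are therefore defined over $F$. Let $\Pi$ be the sum of the first three, and let $U_0$ be the unipotent group attached to the last two.

Let $U$ be the unipotent radical of the parabolic opposite to the stabilizer of the highest root line. The group $U\times\mathbb G_m$ acts simply transitively on an open subset of $\mathcal O'$. Its subgroup $U_0\times\mathbb G_m$ acts simply transitively on an open subset of $\Pi$.

Since $U$ is unipotent, there is an affine space $B\subset U$ through $1$ such that multiplication $B\times U_0\to U$ is an isomorphism. So for every $g\in G'(F)$ the map
$$B\times\Pi\dashrightarrow\mathcal O',\qquad(u,z)\longmapsto guz \tag{6}$$
is birational.

**Step 4: transversality.** We claim that $\mu$ is injective on $g\Pi$ for general $g$. It suffices to find one such $g$ over $\bar F$.

Place $\mathfrak s$ in a root subalgebra $\mathfrak{so}_8=\Lambda^2(W_1\perp W_2)$, with $\dim W_j=4$, as the summand $\Lambda^+W_1$ of $\Lambda^2W_1=\Lambda^+W_1\oplus\Lambda^-W_1$. Let $W$ be the graph of an anti-isometry $W_1\to W_2$, so that $W$ is totally isotropic. Choose $v\in W$ whose component $v_1\in W_1$ is not isotropic.

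The space $v\wedge W$ is conjugate to a sum of three root spaces whose roots have mutual inner products 1. The Weyl group of $E_8$ is transitive on such triples, so $v\wedge W$ is conjugate to $\Pi$.

This space projects isomorphically onto $v_1\wedge W_1$. The latter meets $\Lambda^-W_1$ trivially, because a nonzero decomposable element of $\Lambda^-W_1$ represents a totally isotropic plane. This proves the claim.

**Step 5: conclusion.** Since $G'(F)$ is Zariski dense, we may choose $g\in G'(F)$ as in Step 4. For general $u\in B$, the linear map $z\mapsto\mu(guz)$ is then an isomorphism $\Pi\to\mathfrak s$. By (6), a dense open subset of $\mathcal O'$ is isomorphic *over $\mathfrak s$* to an open subset of $B\times\mathfrak s$.

The complement of this open subset meets a general fibre of $\mu|_{\mathcal O'}$ in dimension at most 54. Every component of a fibre has dimension at least 55. Hence the fibre over a general $F$-point of $\mathfrak s$ is irreducible and birational to $B=\mathbb A^{55}$.

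Finally, let $S\subset G'$ be the connected subgroup with Lie algebra $\mathfrak s$. The map $\mu$ is equivariant for $S\times\mathbb G_m$, and the orbit of $ih_x/2$ under $S(F)\times F^\times$ is Zariski dense in $\mathfrak s$. So $\Psi$ is isomorphic to one of these general fibres. ∎

**Proposition 6.2.** *The groups $E_7$ and $E_8$ are rational.*

*Proof.* Proposition 6.1 with $F=\mathbb R$, $x=v_\alpha$ and $a=b=1$ shows that $E_7/E_6$ is rational. By Proposition 5.3, so is $E_7$.

Applying Proposition 6.1 at the generic point of $X_1$ gives $X_{1,1}\sim X_1\times\mathbb A^{55}$. By Proposition 5.3,
$$E_8\sim E_6\times X_{1,1}\sim X_1\times\mathbb A^{133}. \tag{7}$$
We show that $X_1\times\mathbb A^{85}$ is already rational.

Let $F_0=\mathbb R(s_1,\dots,s_{30})$, and put
$$b=s_3^2+\dots+s_{30}^2,\qquad a=s_1^2+s_2^2+b .$$
The field $F_0(X_a)$ is the function field of the real variety
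$$\{(x,s)\in\mathcal O\times\mathbb A^{30}:H(x,x)=s_1^2+\dots+s_{30}^2\}.$$
This is a family of smooth affine quadrics over the rational variety $\mathcal O$. By Proposition 4.4(a) and cancellation, the function $H(x,x)$ is a value of the hermitian form $15\langle1\rangle$ over $\mathbb R(\mathcal O)$. It is thus a sum of 30 squares, and the generic quadric has a rational point. So $F_0(X_a)$ is purely transcendental over $\mathbb R$. In particular, it is formally real.

Over $F_0$ we have $\langle1,b\rangle\cong\langle a,ab\rangle$. Hence $X_{1,b}\cong X_{a,ab}$ by (5), and $\langle\!\langle1,b\rangle\!\rangle\cong\langle\!\langle a,ab\rangle\!\rangle$. This Pfister form is a subform of $\varphi$ by (Q3), because $\langle1,1,b\rangle$ is.

Apply Proposition 6.1 to the generic fibres of both $X_{1,b}\to X_1$ and $X_{a,ab}\to X_a$. It gives
$$F_0(X_1)(t_1,\dots,t_{55})\cong F_0(X_a)(t_1,\dots,t_{55}).$$
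The left side is $\mathbb R(X_1\times\mathbb A^{85})$, and the right side is purely transcendental over $\mathbb R$. Now use (7). ∎

## 7. Central quotients

Let $z$ be a central involution of $G$. For $\lambda\in F^\times$, let $z(\lambda)$ be the corresponding class in $H^1(F,\langle z\rangle)$. For a power $n$ of 2, call $(G,z)$ *good of level $n$* if

* both $G$ and $G/\langle z\rangle$ are rational, and
* for every $F$, the class $z(\lambda)$ is trivial in $G$ exactly when $\lambda\in D(n)$.

Let $z_0$ generate the kernel of $\mathrm{Spin}(r)\to SO(r)$. Let $z_+\in \mathrm{Spin}(4k)$ be the image of $-1\in SU(2k)$.

**Lemma 7.1.** *The following pairs are good:*

(a) *$(\mathrm{Spin}(r),z_0)$ for $r\ge3$, with level $n$ determined by $n/2<r\le n$;*

(b) *$(SU(2k),-1)$, $(Sp(k),-1)$, $(SO(4k),-1)$ and $(\mathrm{Spin}(4k),z_+)$, with level the largest power $n$ of 2 dividing $4k$;*

(c) *$E_7$ with its central involution, with level 4.*

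*Proof.* (a) The level is given by (Q4). Rationality of $\mathrm{Spin}(r)$ is due to [PC]; we include a short proof. Write $\tau_v$ for the reflection in $v$. The map $(w,g)\mapsto\tau_{(1,w)}\tau_{(1,0)}g$ is birational from $\mathbb A^{r-1}\times SO(r-1)$ to $SO(r)$. So $\mathrm{Spin}(r)$ is birational to
$$1+|w|^2=\nu(g)y^2,$$
where $\nu(g)$ is the spinor norm of the generic element of $SO(r-1)$.

If $r-1$ is a power of 2, this quadric over $\mathbb R(SO(r-1))$ is isotropic by (Q4). Otherwise, (Q4) shows that $1+|w|^2$ is a spinor norm of $SO(r-1)$ over $\mathbb R(w)$. Translating $g$ then gives $\mathrm{Spin}(r)\sim\mathbb A^{r-1}\times \mathrm{Spin}(r-1)$, and we use induction.

For (b) and (c), it suffices to find a subgroup $S\ni z$ with the Witt property such that $(S,z)$ is good of the stated level. Indeed, $G$ is already known to be rational, and then
$$G/\langle z\rangle\sim G/S\times S/\langle z\rangle\sim G/S\times S\sim G .$$

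(b) Take $S=Sp(n/4)$ if $G=Sp(k)$, and $S=SU(n/2)$ otherwise. Embed it diagonally, with odd multiplicity $4k/n$. An $S$-torsor is trivial exactly when its hermitian form is standard. The Witt property thus follows from (Q1), and the level from (Q2).

Let $S_1\subset S$ be the stabilizer of a unit vector. Then $S/\{\pm1\}$ is an $S_1$-torsor over $S/(S_1\times\{\pm1\})$, which is open in $\mathbb P^{n-1}$. The generic class in $H^1(F,S_1\times\{\pm1\})$ is a pair $(h,\lambda)$ such that $\lambda(h\perp\langle1\rangle)$ is standard. Hence $\lambda\in D(n)$, and $h$ is standard by (Q2) and cancellation. So $S/\{\pm1\}\sim S_1\times\mathbb P^{n-1}$ is rational.

(c) In $E_8$ we have $z=\alpha^\vee(-1)$. If $z(\lambda)$ is trivial in $E_7$, then the state $(1,\dots,1,\lambda,\lambda)$ is neutral. By Proposition 4.2 and (Q2), the hermitian form $6\langle1\rangle\perp\langle\lambda,\lambda\rangle$ is a Pfister form. It equals $8\langle1\rangle$ by (Q3), so $\lambda\in D(4)$.

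We also have $z=(\alpha_2^\vee+\alpha_5^\vee+\alpha_7^\vee)(-1)$. Let $S\cong SU(2)$ be the diagonal subgroup for these three orthogonal roots. Every class of $H^1(F,S)=F^\times/D(4)$ comes from its centre $\langle z\rangle$. By the previous paragraph, $S$ has the Witt property. The pair $(S,z)$ is good of level 4 by (b). ∎

**Proposition 7.2.** *Let $G=\prod G_j$, where each factor is of one of the following kinds:*

* *a rational group with no marked element;*
* *a good pair, with its involution marked;*
* *$\mathrm{Spin}(4k)$ with $k\ge2$, with both $z_0$ and $z_+$ marked.*

*Let $C$ be the group generated by the marked elements. Then $G/Z$ is rational for every subgroup $Z\subset C$.*

*Proof.* We first observe the following. If a product of classes $z(\lambda_z)$, over the marked elements of one factor, is trivial in that factor, then each $\lambda_z$ lies in $D(\text{level of }z)$.

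Only the third kind needs an argument. Projection to $SO(4k)$ gives the claim for $z_+$. The central classes that become trivial form a group, since they are the image of a connecting homomorphism. The claim for $z_0$ follows.

We use induction on the number of marked elements; if there are none, the statement is clear. Choose a marked element $z\in G_j$ of the largest level $n$. If $G_j$ is of the third kind, we can and do take $z=z_0$.

If $z\in Z$, replace $G_j$ by $G_j/\langle z\rangle$. By Lemma 7.1, the induction hypothesis applies.

Suppose that $z\notin Z$. Let $C'$ be generated by the other marked elements. Then
$$Z=\{w\,\ell(w):w\in Z'\}$$
for a subgroup $Z'\subset C'$ and a homomorphism $\ell:Z'\to\langle z\rangle$. Unmarking $z$ and using induction shows that $G/Z'$ is rational. We prove that $G/Z\sim G/Z'$.

Put $N=G_j$ if $G_j$ is of the second kind, and $N=\mathrm{Spin}(4k-1)\subset G_j$ if it is of the third. Then $N\cap C=\langle z\rangle$. Put $Y=G/(N\times Z')$ and $F=\mathbb R(Y)$. Let
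$$(\xi,\lambda)\in H^1(F,N)\times H^1(F,Z')$$
be the generic class of $G\to Y$. The maps $G/Z'\to Y$ and $G/Z\to Y$ are $N$-torsors, with generic classes $\xi$ and $\ell(\lambda)\cdot\xi$. It suffices to show that these classes are equal.

The class $(\xi,\lambda)$ is trivial in $G$. By the first observation, all coordinates of $\lambda$ in factors other than $G_j$ lie in $D(n)$.

If $N=G_j$, then $\xi$ is trivial and $\ell(\lambda)\in D(n)$. Both classes are therefore trivial.

If $N=\mathrm{Spin}(4k-1)$, let $q$ be the quadratic form of $\xi$, and let $\lambda_+$ be the coordinate of $\lambda$ at $z_+\in G_j$. Then
$$\lambda_+(q\perp\langle1\rangle)\cong4k\langle1\rangle .$$
Hence $\lambda_+\in D(n)$, and so $\ell(\lambda)\in D(n)$. Moreover, $q$ is similar to a subform of $n\langle1\rangle$ of dimension $4k-1>n/2$. By (Q4), $\ell(\lambda)$ is a spinor norm of $SO(q)(F)$. The twisted cohomology sequence of $N\to N/\langle z\rangle$ now gives $\ell(\lambda)\cdot\xi=\xi$. ∎

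## 8. Proof of the theorem

**Compact semisimple groups.** Write such a group as $G/Z$, with $G$ simply connected and $Z$ central. The simple factors of $G$ are rational by §2, Propositions 5.1, 5.3 and 6.2, and Lemma 7.1(a). The involutions in Lemma 7.1 generate the 2-torsion of their centres. By Proposition 7.2, $G/Z[2]$ is rational.

Let $T\subset G$ be a maximal torus, of rank $r$. The varieties $G/Z$ and $G/Z[2]$ are torsors over $G/T$ under $T_1=T/Z$ and $T_2=T/Z[2]$. Their generic classes are images of the same class in $H^1(F,T)=T[2]\otimes A$, where $F=\mathbb R(G/T)$.

The two maps $T[2]\to T_1[2]$ and $T[2]\to T_2[2]$ have the same kernel $Z[2]$. They therefore differ by an isomorphism $T_1[2]\to T_2[2]$. This lifts to an isomorphism $T_1\to T_2$, because $GL_r(\mathbb Z)\to GL_r(\mathbb F_2)$ is surjective. The lift identifies the two generic classes. Hence $G/Z\sim G/Z[2]$ is rational.

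**Compact reductive groups.** Let $M$ be such a group, $M'$ its derived group, and $T$ a maximal torus. The Galois group acts by $-1$ on the cocharacter lattice of $T$. So the subtorus $T\cap M'$ has a complement $T'$ defined over $\mathbb R$. Multiplication $M'\times T'\to M$ is an isomorphism of varieties, and $T'$ is a product of circles. Thus $M$ is rational.

**Arbitrary connected groups.** By the Levi decomposition, we may assume that $G$ is reductive. Let $S$ be a maximal split torus. The open Bruhat cell and Hilbert's Theorem 90 give
$$G\sim\mathbb A^m\times Z_G(S)\sim\mathbb A^m\times S\times Z_G(S)/S$$
for some $m$. The group $Z_G(S)/S$ is connected, reductive and anisotropic, hence compact. Therefore $G$ is rational. ∎
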